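# Isoperimetry of hyperbolic surfaces and the double ramification cycle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Pixton's formula for the double ramification cycle computes isoperimetric probabilities for hyperbolic surfaces. Call a bordered surface semistable if the frontier of each geodesic subsurface is at least as long as a prescribed linear function of its area and of the boundary components it contains. In every genus, the Weil–Petersson volume of the semistable locus is the integral of the top degree part of Pixton's class against the exponential of a shifted Weil–Petersson class. The proof writes the indicator function of this locus as an exact sum over simple multicurves, although the subsurfaces that violate the inequalities may cross.

We also show that every bordered surface has a canonical decomposition into semistable pieces. This gives a new partition of unity on Teichmüller space, and expresses Mirzakhani's volumes as positive sums of double ramification integrals. As applications we obtain, for every topology, the exact law of the Cheeger constant of a random hyperbolic surface with funnels, and that of the minimal cut between two boundaries.

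## 1 Introduction

Mirzakhani [Mir07a, Mir07b] gave the classes $\kappa_1$ and $\psi_i$ a meaning in hyperbolic geometry: their intersection numbers are the coefficients of Weil–Petersson volumes. The geometric recursion of Andersen, Borot and Orantin [ABO] extends this dictionary. Sums over multicurves integrate to sums over stable graphs, and in this way both the thick part of moduli space and the Chern characters of conformal blocks are expressed through lengths of geodesics. The thick part is accessible there only below the collar constant, where short geodesics cannot cross.

In this article we treat global conditions on lengths with no smallness assumption, namely isoperimetric inequalities. Crossings do occur, but their contributions cancel exactly. The class that computes the resulting volumes is the one that governs the double ramification cycle.

### 1.1 Main result

Fix $g\ge0$ and $n\ge1$ with $2g-2+n>0$. Let $\mathcal M_{g,n}(L)$ be the moduli space of hyperbolic surfaces of genus $g$ with geodesic boundaries of lengths $L\in\mathbb R_{\ge0}^n$, where length $0$ means a cusp. We write $\mathrm{Vol}$ for the Weil–Petersson measure and $V_{g,n}(L)$ for its total mass.

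A *geodesic subsurface* $S$ of $X\in\mathcal M_{g,n}(L)$ is the closure of a union of components of the complement of a simple geodesic multicurve. We allow $S=\emptyset$ and $S=X$. We denote by $\partial_0S$ the frontier of $S$ in $X$, and by $I(S)\subseteq\{1,\dots,n\}$ the set of boundaries and cusps of $X$ that belong to $S$.

**Definition 1.1.** Given *charges* $(a,k)\in\mathbb R^n\times\mathbb R$, put
$$
F(S)=\ell(\partial_0S)-k\,|\chi(S)|+\sum_{i\in I(S)}a_i .
$$
We say that $S$ is *destabilising* if $F(S)<0$, and that $X$ is *semistable* if it has no destabilising subsurface. The charges are *balanced* if $\sum_i a_i=k(2g-2+n)$.

One may think of a fluid produced at rate $k$ in each pair of pants and leaving through the $i$-th boundary at rate $a_i$. Semistability says that no multicurve is too short to let it pass.

The balancing condition is also the condition under which Pixton defines his classes $\mathsf P^d_g(a,k)\in H^{2d}(\overline{\mathfrak M}_{g,n})$ on the moduli space of stable curves, for integer charges. We recall them in Section 2.2. The class $\mathsf P_g^g$ is the $k$-twisted double ramification cycle [JPPZ, BHPSS]. Each $\mathsf P^d_g$ is a polynomial in $(a,k)$ of degree at most $2d$. We denote by $\widetilde{\mathsf P}^d_g$ its homogeneous part of degree $2d$, which makes sense for real charges.

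**Theorem 1.2.** *Let $(a,k)$ be balanced, with $|a_i|\le L_i$ for all $i$. Then*
$$
\mathrm{Vol}\{X\in\mathcal M_{g,n}(L)\text{ semistable}\}
=\sum_{d=0}^{g}\int_{\overline{\mathfrak M}_{g,n}}\widetilde{\mathsf P}^d_g(a,k)\,
\exp\Big(\big(2\pi^2+\tfrac{k^2}{2}\big)\kappa_1+\sum_{i=1}^n\frac{L_i^2-a_i^2}{2}\,\psi_i\Big).
\tag{1.1}
$$

For zero charges this is Mirzakhani's formula. In general the volume is a single polynomial in $(L,a,k)$, with no chamber structure. In genus $0$ only $\widetilde{\mathsf P}^0_0=1$ contributes, and the volume is
$$
\lambda^{n-3}\,V_{0,n}\Big(\sqrt{\tfrac{L_1^2-a_1^2}{\lambda}},\dots,\sqrt{\tfrac{L_n^2-a_n^2}{\lambda}}\Big),
\qquad \lambda=1+\frac{k^2}{4\pi^2}.
\tag{1.2}
$$
Conversely, since $\pi$ is transcendental, the volumes (1.1) determine the integral of each $\widetilde{\mathsf P}^d_g$ against every monomial in $\kappa_1,\psi_1,\dots,\psi_n$.

The geometric input is an identity that holds on each individual surface.

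**Theorem 1.3.** *Let $k\ge0$ and $|a_i|\le L_i$, the charges not necessarily being balanced. The destabilising subsurfaces of $X$, ordered by inclusion, form a finite poset which is empty or contractible. Consequently*
$$
\mathbf 1_{X\text{ semistable}}=\sum_{m\ge0}(-1)^m\,\#\{S_1\subsetneq\dots\subsetneq S_m\text{ destabilising}\}.
\tag{1.3}
$$

### 1.2 A canonical decomposition

Assume $L\ne0$. Cut $X$ along a simple geodesic multicurve whose components are cooriented. Give each boundary of each piece a charge:

- its length, if it is a boundary of $X$ or if the coorientation leaves the piece through it;
- minus its length otherwise.

The *slope* $k_Y$ of a piece $Y$ is the sum of its charges divided by $|\chi(Y)|$, so that these charges and $k_Y$ are balanced. The multicurve is *increasing* if the slope increases strictly across each component, in the direction of the coorientation.

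By Theorem 1.2, the volume of the semistable pieces of type $(g,n)$ with charges $a$ is
$$
U_{g,n}(a)=\sum_{d=0}^g\int_{\overline{\mathfrak M}_{g,n}}\widetilde{\mathsf P}^d_g(a,k)\,e^{(2\pi^2+k^2/2)\kappa_1},
\qquad k=\frac{\sum_i a_i}{2g-2+n}.
$$
We also define
$$
\mathsf k(X)=\min_{S\ne\emptyset}\frac{\ell(\partial S)}{|\chi(S)|},
$$
where $\partial S$ includes the boundaries of $X$ lying in $S$.

**Theorem 1.4.** *Every $X\in\mathcal M_{g,n}(L)$ has exactly one increasing multicurve, possibly empty, all of whose pieces are semistable. Its least slope is $\mathsf k(X)$. For $t\ge0$ we have*
$$
\mathrm{Vol}\{\mathsf k(X)\ge t\}
=\sum_{\Gamma}\frac1{\#\mathrm{Aut}\,\Gamma}\sum_{o}\int_{\Delta_{\Gamma,o}(t)}\prod_{v}U_{g_v,n_v}(a^v)\prod_e\ell_e\,d\ell_e .
\tag{1.4}
$$
*Here $\Gamma$ runs over the stable graphs of type $(g,n)$ and $o$ over the orientations of their edges. The vector $a^v$ lists the charges at the vertex $v$. The domain $\Delta_{\Gamma,o}(t)$ is the bounded polyhedron of edge lengths for which the slopes increase along each edge and are all at least $t$.*

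At $t=0$ the left-hand side of (1.4) is $V_{g,n}(L)$. Like the Mirzakhani–McShane identity, the theorem therefore gives a partition of unity that computes Weil–Petersson volumes. Here exactly one term is non-zero at each point, and the building blocks are double ramification integrals without $\psi$-classes.

### 1.3 Applications

Let $\widehat X$ be the complete surface obtained by attaching a funnel to each boundary of positive length. For $L\neq0$, its *Cheeger constant* $\mathsf h(X)$ is the infimum of $\ell(\partial R)/\mathrm{Area}(R)$ over compact subsurfaces $R\subset\widehat X$. It is related to $\mathsf k$ by $\mathsf h=\mathsf k/\sqrt{4\pi^2+\mathsf k^2}$ (Lemma 7.1). So (1.4) is the exact law of the Cheeger constant.

**Corollary 1.5.** *Let $X$ be Weil–Petersson random in $\mathcal M_{g,n}(L)$ with $L\neq 0$, and put $k_{\max}=\sum_iL_i/(2g-2+n)$.*

1. *The law of $\mathsf k(X)$ consists of a piecewise polynomial density on $(0,k_{\max})$ and an atom of mass $U_{g,n}(L)/V_{g,n}(L)$ at $k_{\max}$.*
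2. *If $L=(L_1,0,\dots,0)$ and $0\le k\le k_{\max}$, then $\mathrm{Vol}\{\mathsf k(X)\ge k\}$ is the polynomial (1.1) with $a=((2g-2+n)k,0,\dots,0)$.*

In genus $0$, the surfaces with $\mathsf k=k_{\max}$ thus have total volume $(1-\mathsf h^2)^{3-n}\,V_{0,n}(0)$. This depends on the boundary lengths only through their sum.

For $n\ge2$, let $\mathsf m(X)$ be the least length of a multicurve separating the first boundary from the second, these two boundaries being themselves allowed.

**Corollary 1.6.** *For $0\le m\le\min(L_1,L_2)$, the volume of $\{\mathsf m(X)\ge m\}$ is the polynomial (1.1) with $k=0$ and $a=(m,-m,0,\dots,0)$.*

### 1.4 Relation with earlier work

The results we know on Cheeger constants in the Weil–Petersson model are asymptotic, such as the bounds of [Mir13] and [BCP]. We know of no earlier exact law valid in all genera. Our method does not apply to the Cheeger constant of closed surfaces, where the constraint that $R$ has at most half the area destroys the convexity we use. The reduction of isoperimetric problems to curves equidistant from geodesics goes back to Adams and Morgan [AM]; see also [Ben].

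The closest volume computations are the formula for the thick part in [ABO, §7.3] and the work of Budd and Zonneveld [BZ] on tight boundaries. In genus $0$, the curve realising $\mathsf m(X)$ is the one along which [BZ] cut a cylinder into two half-tight cylinders. In higher genus their tightness concerns homotopy classes, while our conditions concern homology classes.

On the algebraic side, [JPPZ] noted that the classes $\mathsf P^d_g$ with $d<g$ lacked a geometric interpretation. The top degree part was singled out by Bae, Molcho and Pixton [BMP, §6] in their work on compactified Jacobians. Theorem 1.2 interprets it in hyperbolic geometry, for all $d$ at once. Polynomiality in the charges is due to Pixton and Zagier [Pix] and to Spelier [Spe]. Lemma 4.1 below is Zagier's spanning tree formula, which we reprove in the form we need.

The cut-and-paste argument of Section 3 is in the spirit of the complex of minimising cycles of [BBM]. Theorem 1.4 is modelled on the Harder–Narasimhan filtration and its version for lattices [Gra]. Its analogue for graphs, Lemma 6.1, is a case of Fujishige's theorem [Fuj].

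## 2 Background

### 2.1 Multicurves and integration

Let $M'$ be the set of simple multicurves with no peripheral and no parallel components, including the empty one. We always realise them by geodesics. Each $c\in M'$ has a dual stable graph $\Gamma_c$, whose vertices are the pieces of $X\setminus c$ and whose edges carry the lengths $\ell_e$ of the components of $c$.

For a vertex $v$ of genus $g_v$ and valence $n_v$, legs included, put $|\chi_v|=2g_v-2+n_v$. Let $\xi_\Gamma:\prod_v\overline{\mathfrak M}_{g_v,n_v}\to\overline{\mathfrak M}_{g,n}$ be the glueing map, and let $\Psi_e$ be the sum of the two $\psi$-classes at the edge $e$. We have $\xi_\Gamma^*\kappa_1=\sum_v\kappa_1(v)$.

Volumes are taken in the orbifold sense, so that $V_{1,1}(L)=(L^2+4\pi^2)/48$. We use two theorems of Mirzakhani [Mir07a, Mir07b]. The first is
$$
V_{g,n}(L)=\int_{\overline{\mathfrak M}_{g,n}}\exp\Big(2\pi^2\kappa_1+\tfrac12\sum_iL_i^2\psi_i\Big).
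\tag{2.1}
$$

The second is her integration formula, in the form of [ABO, §7.2]. For each $\Gamma$, let $\Xi_\Gamma$ be a bounded measurable function of the edge lengths and of the moduli $Y_v$ of the pieces. Assume that it is invariant under $\mathrm{Aut}\,\Gamma$ and has bounded support in the lengths. Then
$$
\int_{\mathcal M_{g,n}(L)}\sum_{c\in M'}\Xi_{\Gamma_c}\;d\mathrm{Vol}
=\sum_\Gamma\frac1{\#\mathrm{Aut}\,\Gamma}\int_{\mathbb R_+^{E}}\Big(\int\Xi_\Gamma\prod_vd\mathrm{Vol}(Y_v)\Big)\prod_e\ell_e\,d\ell_e .
\tag{2.2}
$$

### 2.2 Pixton's formula

Charges $(a,k)$ define on each stable graph the vertex weights
$$
q_v=k|\chi_v|-\sum_{i\text{ leg at }v}a_i .
\tag{2.3}
$$
These sum to zero when the charges are balanced. Orient the edges arbitrarily. For $w\in\mathbb R^E$, let $\partial w(v)$ be the sum of the $w_e$ over edges leaving $v$ minus their sum over edges entering $v$.

For balanced integer charges, $\mathsf P^d_g(a,k)$ is the part of complex degree $d$ of
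$$
e^{-\frac{k^2}2\kappa_1+\frac12\sum_ia_i^2\psi_i}\sum_\Gamma\frac{\xi_{\Gamma*}}{\#\mathrm{Aut}\,\Gamma}
\Bigg[\frac1{r^{b_1(\Gamma)}}\sum_{\substack{w\in\{0,\dots,r-1\}^E\\ \partial w\equiv q\bmod r}}\ \prod_e\frac{1-e^{-w_e(r-w_e)\Psi_e/2}}{\Psi_e}\Bigg]_{r=0}.
\tag{2.4}
$$
The bracket is a polynomial in $r$ for large $r$, and this polynomial is evaluated at $r=0$. Our class is $2^{-d}$ times the one defined in [JPPZ, §1.1]. The only property we need from algebraic geometry is the following.

**Theorem 2.1** (Clader–Janda [CJ]). *For all balanced integer charges and all $d>g$, we have $\mathsf P^d_g(a,k)=0$.*

## 3 Destabilising subsurfaces

In this section $k\ge0$ and $|a_i|\le L_i$. We define $\rho\ge0$ by $k=2\pi\sinh\rho$.

The Euler characteristic does not behave additively when one takes the union and the intersection of two geodesic subsurfaces and then straightens them. We therefore compare $F$ with a functional on arbitrary regions, for which cutting and pasting is exact.

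### 3.1 Regions

A *region* is a closed two-dimensional submanifold $R\subseteq\widehat X$, possibly empty or disconnected, with compact piecewise smooth boundary. Let $I(R)$ be the set of ends of $\widehat X$ contained in $R$. Let $E_i$ be the $i$-th funnel, with $E_i=\emptyset$ for a cusp. Put
$$
\mathcal A(R)=\int_{\widehat X}\Big(\mathbf 1_R-\sum_{i\in I(R)}\mathbf 1_{E_i}\Big),
\qquad
\mathcal F(R)=\cosh\rho\;\ell(\partial R)-\sinh\rho\;\mathcal A(R)+\sum_{i\in I(R)}a_i .
$$
If $\partial R$ and $\partial R'$ meet transversally, then
$$
\mathcal F(R\cup R')+\mathcal F(R\cap R')=\mathcal F(R)+\mathcal F(R'),
\tag{3.1}
$$
because each of the three terms of $\mathcal F$ has this property.

For a component $\beta$ of $\partial R$, let $K(\beta)$ be its total geodesic curvature, corners included. The Gauss–Bonnet formula gives
$$
\mathcal A(R)=\sum_{\beta}K(\beta)-2\pi\chi(R).
\tag{3.2}
$$
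To see this, truncate the ends along equidistant curves and horocycles. The total curvature of the curve truncating a funnel equals the area of the part of the funnel that is kept. The contribution of a horocycle tends to $0$.

**Straightening.** For each component $Y$ of $R$, consider the image of $\pi_1(Y)$ in $\pi_1(\widehat X)$. If it is non-abelian, project the convex hull of its limit set to $X$. Let $R^*$ be the union of these projections. By construction,
$$
R\subseteq R'\ \Longrightarrow\ R^*\subseteq R'^*.
$$
If $S$ is a geodesic subsurface and $\widehat S=S\cup\bigcup_{i\in I(S)}E_i$, then $(\widehat S)^*=S$.

**Lemma 3.1.** *For every region $R$, the set $R^*$ is a geodesic subsurface and $F(R^*)\le\mathcal F(R)$.*

**Proof.** We first remove the contractible components of $\partial R$. Let $D$ be a maximal disc bounded by one of them. Modify $R$ inside $D$ so that it agrees with what lies just outside $D$. This changes neither $I(R)$ nor $R^*$. The perimeter drops by at least $\ell(\partial D)$, and $\mathcal A$ changes by at most $\mathrm{Area}(D)\le\ell(\partial D)$. So $\mathcal F$ does not increase.

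We may now assume that all components of $\partial R$ are essential. Each component of $R$, or of its complement, is then an annulus or an incompressible subsurface of negative Euler characteristic. The latter have geodesic representatives with disjoint interiors, and $R^*$ is the union of the representatives of those lying in $R$. Hence $R^*$ is a geodesic subsurface and $\chi(R^*)=\chi(R)$.

For a component $\beta$ of $\partial R$, let $\ell^*(\beta)$ be the length of the geodesic homotopic to it, or $0$ if $\beta$ surrounds a cusp. We claim that
$$
\ell^*(\beta)+\sinh\rho\;K(\beta)\le\cosh\rho\;\ell(\beta).
\tag{3.3}
$$
If $\beta$ surrounds a cusp, then $|K(\beta)|$ is the area it encloses, which is at most $\ell(\beta)$.

Otherwise, lift $\beta$ to the annular cover, with metric $dy^2+\cosh^2y\,ds^2$. Choose the sign of $y$ so that $R$ lies on the side of $\beta$ facing $y=-\infty$, and orient $\beta$ so that $\int_\beta ds=\ell^*(\beta)$. Gauss–Bonnet, applied to the annulus between $\beta$ and a curve $y=\mathrm{const}\ll0$, gives $K(\beta)=\int_\beta\sinh y\,ds$. By Cauchy–Schwarz,
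$$
|1+\sinh\rho\sinh y|\le\cosh\rho\cosh y .
$$
Since $\cosh y\,|ds|$ is at most the element of arc length, (3.3) follows.

Combining (3.2) and (3.3), we get
$$
\mathcal F(R)\ge\sum_\beta\ell^*(\beta)-k|\chi(R^*)|+\sum_{i\in I(R)}a_i .
$$
Each component of $\partial_0R^*$ is homotopic to some non-peripheral $\beta$. If no $\beta$ is peripheral to the $i$-th end, the component of $\widehat X\setminus\partial R$ containing that end has negative Euler characteristic, so $i\in I(R)$ if and only if $i\in I(R^*)$. If some $\beta$ is peripheral to that end, it contributes $L_i\ge|a_i|$ to the first sum, which covers any discrepancy at $i$. The right-hand side is therefore at least $F(R^*)$. □

**Thickening.** For $t>0$, let $N_t(S)$ be the closed $t$-neighbourhood of $\widehat S$ in $\widehat X$. Its boundary lies on finitely many closed equidistant curves, and it is a region for all $t$ outside a discrete set.

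**Lemma 3.2.** *For such $t$ we have $\mathcal F(N_t(S))\le F(S)+\big(\cosh(t-\rho)-1\big)\,\ell(\partial_0S)$.*

**Proof.** Consider the points of $\partial_0S$ whose outward normal segment of length $t$ realises the distance to $\widehat S$. Let $p\le\ell(\partial_0S)$ be the measure of this set.

Every point of $\partial N_t(S)$ is the end of such a segment, so $\ell(\partial N_t(S))\le p\cosh t$. The interiors of these segments are disjoint and lie in $N_t(S)\setminus\widehat S$, so $\mathcal A(N_t(S))\ge2\pi|\chi(S)|+p\sinh t$. Finally $I(N_t(S))=I(S)$. Hence
$$
\mathcal F(N_t(S))\le p\cosh(t-\rho)-k|\chi(S)|+\sum_{i\in I(S)}a_i. \qquad\square
$$

No embeddedness of the equidistant curves is needed here. This is why the charges need not be small.

### 3.2 Proof of Theorem 1.3

The frontier of a destabilising subsurface has bounded length, so the poset $\mathcal D$ of these subsurfaces is finite. Assume it is non-empty, and let $S_0$ minimise $F$ among all geodesic subsurfaces.

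Choose generic $t,t_0>0$ close to $\rho$. Then for every $S\in\mathcal D$, the sets $N=N_t(S)$ and $N_0=N_{t_0}(S_0)$ are regions with transverse boundaries. Put
$$
\phi(S)=(N\cup N_0)^*.
$$
The map $\phi$ preserves inclusions, and $\phi(S)$ contains both $S$ and $S_0$. Using in turn the minimality of $S_0$, Lemma 3.1, the identity (3.1) and Lemma 3.2, we find
$$
F(\phi(S))+F(S_0)\le F\big((N\cup N_0)^*\big)+F\big((N\cap N_0)^*\big)
\le\mathcal F(N)+\mathcal F(N_0)\le F(S)+F(S_0)+\delta ,
$$
where $\delta\to0$ as $t,t_0\to\rho$. Since $\mathcal D$ is finite, we can take $\delta<\min_{S\in\mathcal D}|F(S)|$. Then $\phi$ maps $\mathcal D$ to itself.

Pointwise comparable order-preserving maps of a poset are homotopic [Qui]. As $S\subseteq\phi(S)\supseteq S_0$, the identity of $\mathcal D$ is homotopic to a constant, so $\mathcal D$ is contractible. The right-hand side of (1.3) is $1-\chi(\mathcal D)$, and the identity follows. □

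### 3.3 A sum over multicurves

Let $\Gamma$ be a graph with vertex weights $q$ and edge lengths $\ell\in(0,\infty]^E$. For a set $U$ of vertices, let $\delta U$ be the set of edges joining $U$ to its complement. Define
$$
\Phi_\Gamma(\ell)=\mathbf 1\big[\,q(U)\le\ell(\delta U)\text{ for all }U\,\big],
\qquad
W_\Gamma(\ell)=\sum_{A\subseteq E}(-1)^{\#A}\,\Phi_\Gamma(\ell^A),
$$
where $\ell^A$ is obtained by giving infinite length to the edges in $A$.

If $\ell_e\ge\sum_v|q_v|$, making $\ell_e$ infinite does not affect $\Phi_\Gamma$, so $W_\Gamma(\ell)=0$. Thus $W_\Gamma$ has bounded support.

For $c\in M'$, write $\Phi_c$ and $W_c$ for the values on $\Gamma_c$ with the weights (2.3). Giving an edge infinite length amounts to contracting it. By Möbius inversion,
$$
\Phi_c=\sum_{c'\subseteq c}W_{c'} .
\tag{3.4}
$$

**Proposition 3.3.** *For every $X$ we have $\mathbf 1_{X\text{ semistable}}=\sum_{c\in M'}W_c$, and the sum is finite.*

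**Proof.** Subsurfaces $S$ with $\partial_0S\subseteq c$ correspond to sets $U$ of vertices of $\Gamma_c$, and $F(S)=\ell(\delta U)-q(U)$. This function of $U$ is submodular. Suppose it takes negative values, and let $U_0$ minimise it. Then $U\mapsto U\cup U_0$ contracts the poset of sets where it is negative, as in Section 3.2.

So $\Phi_c$ is the signed count of the chains in (1.3) whose frontiers lie in $c$. By (3.4), $W_c$ is the signed count of the chains for which the union of the frontiers is exactly $c$. Nested subsurfaces have frontiers that do not cross, so every chain is counted for exactly one $c\in M'$. We conclude by (1.3). □

## 4 Flows on graphs and Pixton's weights

Let $\Gamma$ be a connected graph with oriented edges, loops allowed, and let $q$ be real vertex weights with zero sum. Gale's theorem [Gal] states that, for finite lengths, $\Phi_\Gamma(\ell)=1$ if and only if the polytope
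$$
\Pi(\ell)=\{w\in\mathbb R^E:\ \partial w=q,\ |w_e|\le\ell_e\text{ for all }e\}
$$
is non-empty. We will show that Pixton's weights and the moments of $W_\Gamma$ come from the same sum over spanning trees.

For a spanning tree $T$, let $w^T$ be the solution of $\partial w=q$ supported on $T$. For $e\notin T$, let $z^{T,e}$ be the cycle supported on $T\cup\{e\}$ with coefficient $1$ on $e$. For $x\in\mathbb C^E$ put $x_{T,e}=\langle x,z^{T,e}\rangle$ and
$$
G(x)=\sum_Te^{\langle x,w^T\rangle}\prod_{e\notin T}\frac{x_e}{e^{x_{T,e}}-1},
\qquad
\widetilde G(x)=\sum_Te^{\langle x,w^T\rangle}\prod_{e\notin T}\frac{x_e}{x_{T,e}} .
$$
Let $G_D$ and $\widetilde G_D$ be their homogeneous components of degree $D\ge0$ in $x$. A priori these are rational functions of $x$. Since $w^T$ is linear in $q$, the function $G_D$ is a polynomial of degree at most $D$ in $q$, and its part of degree $D$ in $q$ is $\widetilde G_D$.

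Number the edges, and put $\varepsilon_e=3^{-j}$ for the $j$-th one. No non-empty signed sum of distinct $\varepsilon_e$ is an integer. Moreover, no $x_{T,e}$ vanishes on the torus $|x_e|=\varepsilon_e$.

### 4.1 The constant term

**Lemma 4.1.** *The functions $G_D$ and $\widetilde G_D$ are polynomials in $x$. If $q$ is integral and $Q(w,r)$ is a polynomial, then*
$$
\Big[r^{-b_1(\Gamma)}\sum_{\substack{w\in\{0,\dots,r-1\}^E\\ \partial w\equiv q\bmod r}}Q(w,r)\Big]_{r=0}=Q(\partial_x,0)\,G(x)\Big|_{x=0}.
$$

**Proof.** Let $q$ be integral and $r$ large. The sum runs over the lattice points of the polytopes
$$
P_m=\{w:\ \partial w=q+rm,\ -\varepsilon_e\le w_e\le r-\varepsilon_e\},
$$
where $m$ is an integral vertex weight with zero sum.

At a vertex of $P_m$, the edges whose coordinate is not at a bound form a forest. They form a spanning tree $T$, since otherwise some cut would give an integral signed sum of the $\varepsilon_e$. The vertices of all the $P_m$ together are thus the points
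$$
w^T-\sum_{e\notin T}\varepsilon_ez^{T,e}+r(\eta^T+\theta),\qquad\theta\in\{0,1\}^{E\setminus T}.
$$
Here $\eta^T\in\{0,1\}^T$ is the unique vector that brings the tree coordinates between their bounds. It depends neither on $\theta$ nor on $r$.

The lattice points of the tangent cone at this vertex are $w^T+r(\eta^T+\theta)+\sum_{e\notin T}j_ez^{T,e}$, with $j_e\ge0$ if $\theta_e=0$ and $j_e\le-1$ if $\theta_e=1$. By Brion's theorem [Bri], the generating function of the lattice points of a rational polytope is the sum of those of its tangent cones. Summing the geometric series, and then summing over $\theta$, we obtain
$$
r^{-b_1(\Gamma)}\sum_we^{\langle x,w\rangle}
=\sum_Te^{\langle x,w^T+r\eta^T\rangle}\prod_{e\notin T}\frac{e^{rx_e}-1}{r\,(e^{x_{T,e}}-1)} .
$$

Each homogeneous component of the right-hand side is a polynomial in $r$. It is a polynomial in $x$ for all large $r$, hence for all $r$ by interpolation. At $r=0$ the right-hand side is $G$. This proves the formula, and shows that $G_D$ is a polynomial in $x$ for integral $q$. Interpolation in $q$ extends this to all $q$, and to $\widetilde G_D$. □

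On the torus $|x_e|=\varepsilon_e$ we have $|\widetilde G_D|\le C^{D+1}/D!$ for some constant $C$. By the maximum principle and Cauchy's estimates, after enlarging $C$,
$$
|\widetilde G_D(x)|\le\frac{C^{D+1}\|x\|^D}{D!},\qquad|\partial_x^{\,j}\widetilde G(0)|\le C^{|j|+1}.
\tag{4.1}
$$

### 4.2 Random capacities

Give the edges independent random lengths, with $\ell_e^2/2$ exponentially distributed of rate $\tau_e>0$. The probability that a flow exists is
$$
Z(\tau)=\int_{\mathbb R_+^E}\Phi_\Gamma(\ell)\prod_e\tau_e\ell_e\,e^{-\tau_e\ell_e^2/2}\,d\ell_e .
$$

**Lemma 4.2.** *We have $Z(\tau)=\exp\big(-\frac12\sum_e\tau_e\partial_{x_e}^2\big)\widetilde G(x)\big|_{x=0}$, and this series is entire in $\tau$.*

**Proof.** Let $s_{T,e}=\pm1$ be the sign of $\langle\varepsilon,z^{T,e}\rangle$, and put
$$
w^T(\ell)=w^T-\sum_{e\notin T}s_{T,e}\,\ell_e\,z^{T,e}.
$$

For almost every $\ell$, no proper non-empty set $U$ satisfies an equation $q(U)=\sum_{e\in\delta U}\pm\ell_e$. At each vertex of $\Pi(\ell)$ the unsaturated edges then form a spanning tree $T$, and the edges of the polytope leave the vertex in directions $\pm z^{T,e}$. The linear form $\langle\varepsilon,\cdot\rangle$ is non-constant in these directions. So if $\Pi(\ell)$ is non-empty, this form has a unique minimising vertex. A vertex with tree $T$ is minimising exactly when it equals $w^T(\ell)$. Therefore, almost everywhere,
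$$
\Phi_\Gamma(\ell)=\sum_T\prod_{e\in T}\mathbf 1\big[\,|w^T(\ell)_e|\le\ell_e\,\big].
$$

The vector $w^T(\ell)$ depends only on the lengths outside $T$. Put $f(w)=\exp(-\frac12\sum_e\tau_ew_e^2)$. Integrating first over the lengths in $T$, we get
$$
Z(\tau)=\sum_T\int_{\mathbb R_+^{E\setminus T}}\Big(\prod_{e\notin T}s_{T,e}\,\partial_{w_e}\Big)f\,\big(w^T(\ell)\big)\,d\ell .
$$

Now write
$$
f(w)=\int_{\varepsilon+i\mathbb R^E}e^{\langle x,w\rangle}\gamma(x)\,dx,\qquad
\gamma(x)=\prod_e\frac{e^{x_e^2/2\tau_e}}{i\sqrt{2\pi\tau_e}} .
$$
On this contour $s_{T,e}x_{T,e}$ has constant positive real part, so all integrals converge absolutely. The integral over $\ell_e$ produces the factor $s_{T,e}x_e/(s_{T,e}x_{T,e})=x_e/x_{T,e}$. Hence $Z(\tau)=\int\widetilde G\,\gamma\,dx$.

By (4.1) we may integrate the Taylor series of $\widetilde G$ term by term. Since $\int x^j\gamma\,dx=\partial^jf(0)$, this gives the stated series. It is entire by (4.1). □

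**Proposition 4.3.** *As entire functions of $u\in\mathbb C^E$,*
$$
\int_{\mathbb R_+^E}W_\Gamma(\ell)\prod_ee^{u_e\ell_e^2/2}\,\ell_e\,d\ell_e
=\Big(\prod_e\frac{1-e^{u_e\partial_{x_e}^2/2}}{u_e}\Big)\widetilde G(x)\Big|_{x=0}.
$$

**Proof.** As $\tau_e\to0$, the length $\ell_e$ tends to infinity in probability. So the expectation of $\Phi_\Gamma(\ell^A)$ is the value of $Z$ with $\tau_e=0$ for $e\in A$. By Lemma 4.2, the expectation of $W_\Gamma$ is
$$
\Big(\prod_e\big(e^{-\tau_e\partial_{x_e}^2/2}-1\big)\Big)\widetilde G(x)\Big|_{x=0}.
$$
Divide by $\prod_e\tau_e$ and put $u=-\tau$. The left-hand side of the proposition is entire because $W_\Gamma$ has bounded support. □

## 5 Integration over the moduli space

**Proof of Theorem 1.2.** For balanced charges, replacing $(a,k)$ by $(-a,-k)$ replaces $F(S)$ by the value of $F$ on the complementary subsurface. Both sides of (1.1) are unchanged, so we may assume $k\ge0$.

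We integrate Proposition 3.3 using (2.2) and (2.1). The semistable locus has volume
$$
\sum_\Gamma\frac1{\#\mathrm{Aut}\,\Gamma}\int W_\Gamma(\ell)\prod_vV_{g_v,n_v}\prod_e\ell_e\,d\ell_e
=\int_{\overline{\mathfrak M}_{g,n}}e^{2\pi^2\kappa_1+\frac12\sum_iL_i^2\psi_i}\;\Omega ,
$$
where
$$
\Omega=\sum_\Gamma\frac{\xi_{\Gamma*}}{\#\mathrm{Aut}\,\Gamma}\Big[\int W_\Gamma(\ell)\prod_ee^{\Psi_e\ell_e^2/2}\,\ell_e\,d\ell_e\Big].
$$

On the other hand, Lemma 4.1 shows that the bracket in Pixton's formula (2.4) equals
$$
\Big(\prod_e\frac{1-e^{\Psi_e\partial_{x_e}^2/2}}{\Psi_e}\Big)G(x)\Big|_{x=0}.
$$
A monomial $\prod_e\Psi_e^{m_e-1}$ pushes forward to a class of degree $|m|=\sum_em_e$. Its coefficient is a constant multiple of $\partial_x^{2m}G(0)$. This is a polynomial in the charges of degree at most $2|m|$, whose part of degree $2|m|$ is $\partial_x^{2m}\widetilde G(0)$.

So $\mathsf P^d_g$ has degree at most $2d$ in the charges, and $\widetilde{\mathsf P}^d_g$ is obtained by replacing $G$ with $\widetilde G$. By Proposition 4.3,
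$$
\sum_{d\ge0}\widetilde{\mathsf P}^d_g(a,k)=e^{-\frac{k^2}2\kappa_1+\frac12\sum_ia_i^2\psi_i}\;\Omega .
$$
By Theorem 2.1, the polynomials $\mathsf P^d_g$ with $d>g$ vanish at all balanced integer charges. They therefore vanish identically, and so do the $\widetilde{\mathsf P}^d_g$. This proves (1.1). □

**Remark 5.1.** The hypothesis $|a_i|\le L_i$ cannot be dropped. For type $(0,4)$ with $k=0$ and $a=(m,-m,0,0)$, the right-hand side of (1.1) is $V_{0,4}(L)-m^2$, which is negative for large $m$.

## 6 The canonical decomposition

We first prove Theorem 1.4 for graphs, and then transfer it to surfaces with Proposition 3.3. Cutting a stable graph with edge lengths along a set of oriented edges defines charges and slopes as in Section 1.2. We call a piece semistable if $\Phi=1$ for its charges. We write $L(U)$ for the total length of the legs at a set $U$ of vertices, and $|\chi(U)|=\sum_{v\in U}|\chi_v|$.

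**Lemma 6.1.** *A stable graph with edge lengths has exactly one increasing set of oriented edges whose pieces are semistable. Its least slope is*
$$
\min_{U\ne\emptyset}\frac{\ell(\delta U)+L(U)}{|\chi(U)|}.
$$

**Proof.** For $w$ in the box $|w_e|\le\ell_e$, put $k_v(w)=(\partial w(v)+L(v))/|\chi_v|$. We minimise $\sum_v|\chi_v|\,k_v(w)^2$ over the box. By strict convexity in the $k_v$, all minimisers give the same vector $(k_v)$. By the first-order conditions, $w$ is a minimiser if and only if every edge whose ends have different values of $k_v(w)$ is saturated towards the larger value.

Given a minimiser, cut along these edges, oriented towards the larger value. On each piece $k_v$ is constant and equal to the slope. The restriction of $w$ shows that the piece is semistable. This proves existence.

Conversely, take an increasing set of edges with semistable pieces. Saturate these edges, and use Gale's theorem to choose a flow on each piece. The resulting $w$ has $k_v(w)$ equal to the slope of the piece containing $v$, so it is a minimiser. The set of edges and its orientation can be read off from $(k_v)$, which proves uniqueness.

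Finally, $\sum_{v\in U}|\chi_v|k_v\le\ell(\delta U)+L(U)$ for every $U$, with equality when $U$ is the set where $k_v$ is least. □

**Proof of Theorem 1.4.** Let $\vec d$ be an increasing multicurve on $X$. Let $S$ be the union of its pieces whose slope is at most a given value. The coorientation leaves $S$ through all of $\partial_0S$, so
$$
\ell(\partial S)=\sum_{Y\subseteq S}k_Y|\chi(Y)| .
$$
Taking the least slope shows that all slopes are positive. It follows that $\ell(\partial S)\le\sum_iL_i$. Every component of $\vec d$ lies in the frontier of such an $S$. So there are finitely many increasing multicurves, and the polyhedra $\Delta_{\Gamma,o}(t)$ are bounded.

Fix $t\ge0$. Put $e_t(\vec d)=1$ if $\vec d$ is increasing with all slopes at least $t$, and $e_t(\vec d)=0$ otherwise. Consider
$$
\mathcal N_t(X)=\sum_{\vec d}e_t(\vec d)\prod_{Y}\mathbf 1_{Y\text{ semistable}},
$$
where $Y$ runs over the pieces of $\vec d$. Proposition 3.3 applies to each piece with its own charges. It gives the finite sum
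$$
\mathcal N_t(X)=\sum_{c\in M'}T_c,\qquad
T_c=\sum_{\vec d\subseteq c}e_t(\vec d)\prod_YW_{c\cap Y^\circ}.
$$
By (3.4), applied in each piece,
$$
\sum_{c'\subseteq c}T_{c'}=\sum_{\vec d\subseteq c}e_t(\vec d)\prod_Y\Phi_{c\cap Y^\circ}.
$$
By Lemma 6.1, the right-hand side is $1$ if $\ell(\delta U)+L(U)\ge t|\chi(U)|$ for all sets $U$ of vertices of $\Gamma_c$, and $0$ otherwise. This is $\Phi_c$ for the charges $(a,k)=(L,t)$. By Möbius inversion, $T_c$ is $W_c$ for these charges. Proposition 3.3 now gives
$$
\mathcal N_t(X)=\mathbf 1\big[X\text{ is semistable for }(L,t)\big]=\mathbf 1[\mathsf k(X)\ge t].
$$

For $t=0$ this is the existence and uniqueness statement. Letting $t$ vary shows that the least slope is $\mathsf k(X)$. Formula (1.4) follows by integrating $\mathcal N_t$ with (2.2) and applying Theorem 1.2 to each piece. □

## 7 Cheeger constants and minimal cuts

### 7.1 Proof of the corollaries

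**Lemma 7.1.** *If $L\neq0$ and $\mathsf k(X)=2\pi\sinh\rho$, then $\mathsf h(X)=\tanh\rho$.*

**Proof.** Use the charges $(a,k)=(L,\mathsf k(X))$, for which $X$ is semistable. For a compact region $R$, Lemma 3.1 gives
$$
\cosh\rho\,\ell(\partial R)-\sinh\rho\,\mathrm{Area}(R)=\mathcal F(R)\ge0 .
$$
So $\mathsf h\ge\tanh\rho$.

Conversely, let $S$ realise $\mathsf k(X)$, and let $R$ be the $t$-neighbourhood of $S$ in $\widehat X$, with no funnel added to $S$. The proof of Lemma 3.2, with $\partial S$ in place of $\partial_0S$, gives
$$
\cosh\rho\,\ell(\partial R)-\sinh\rho\,\mathrm{Area}(R)\le\big(\cosh(t-\rho)-1\big)\,\ell(\partial S).
$$
We have $\mathrm{Area}(R)\ge2\pi$. Truncating the cusps along short horocycles and letting $t\to\rho$, we get $\mathsf h\le\tanh\rho$. □

**Proof of Corollary 1.5.** In (1.4), the graph without edges has slope $k_{\max}$ and contributes the atom. Graphs with loops do not contribute. On any other graph, the slopes are non-constant affine functions of the edge lengths, and the least one is smaller than $k_{\max}$. The integrand is a polynomial, so the least slope has a piecewise polynomial density. This proves the first part.

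For the second part, $\mathsf k(X)\ge k$ means that $X$ is semistable for the charges $(L,k)$. Compare these with the balanced charges $a=((2g-2+n)k,0,\dots,0)$. For both, no subsurface containing the first boundary is destabilising. On all other subsurfaces the two functions $F$ agree. Since $a_1\le L_1$, Theorem 1.2 applies. □

**Proof of Corollary 1.6.** For these charges, a destabilising subsurface is one that contains the second boundary, does not contain the first, and has a frontier shorter than $m$. As $m\le\min(L_1,L_2)$, there is none exactly when $\mathsf m(X)\ge m$. □

### 7.2 Examples

**Genus one.** Take type $(1,2)$ with $L=a=(2k,0)$. A destabilising subsurface is either a one-holed torus or a pair of pants containing the cusp, with frontier shorter than $k$. No two of them are nested. So (1.3) gives the volume
$$
V_{1,2}(2k,0)-\int_0^kV_{1,1}(\ell)\,\ell\,d\ell-\frac12\int_{\ell+\ell'<k}\ell\ell'\,d\ell\,d\ell'
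=\frac{(k^2+4\pi^2)(11k^2+12\pi^2)}{192}.
$$
On the other side of (1.1) we have $\widetilde{\mathsf P}^1_1=\frac{k^2}2(4\psi_1-\kappa_1-\Delta)$, where $\Delta$ is the divisor of reducible curves. The values $\int\kappa_1^2=\frac18$, $\int\kappa_1\psi_1=\frac1{12}$ and $\int\kappa_1\Delta=\frac1{24}$ give the same result.

**Genus two.** For type $(2,1)$ and $0\le k\le L/3$, the chains in (1.3) have length at most $2$. Integrating them gives
$$
\begin{aligned}
\mathrm{Vol}\{\mathsf k\ge k\}={}&V_{2,1}(L)-\frac{\pi^2(L^2+4\pi^2)(L^2+12\pi^2)}{4608}\,k^2-\frac{L^4+24\pi^2L^2+3152\pi^4}{36864}\,k^4\\
&-\frac{7L^2+1436\pi^2}{46080}\,k^6-\frac{7}{2880}\,k^8 .
\end{aligned}
$$
At $L=3k$, Theorem 1.2 predicts that this polynomial is divisible by $(k^2+4\pi^2)^2$, because $\widetilde{\mathsf P}^3_2=\widetilde{\mathsf P}^4_2=0$. Indeed it equals
$$
U_{2,1}(3k)=\frac{(k^2+4\pi^2)^2\,(6515k^4+20376\pi^2k^2+6960\pi^4)}{737280}.
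$$
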